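\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs,enumitem,geometry,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem{emp}[prop]{}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lev}{Lev}

\begin{document}

\title{Construction of negatively curved hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth hypersurfaces in $\bP^n$ of every degree $d\geq C_0n^2$ that carry Hermitian metrics of negative holomorphic sectional curvature, where $C_0$ is an absolute constant. In $(\bP^1)^n$ we obtain every multidegree with entries at least $C_0n$, and this order of growth is the lowest possible.
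\end{abstract}

\maketitle

\section{Introduction}

A compact complex manifold will be called \emph{negatively curved} if it carries a smooth Hermitian metric whose Chern connection has negative holomorphic sectional curvature. By the Ahlfors--Schwarz lemma, such a manifold is Kobayashi hyperbolic \cite[Section 3.7]{kob98}. For hypersurfaces, the expected range of hyperbolicity is given by the following conjecture.

\begin{conj}[Kobayashi]\label{kob}
For $n\geq 3$, a general hypersurface of degree $d\geq 2n-1$ in $\bP^n$ is hyperbolic.
\end{conj}

Siu \cite{siu15} and Brotbek \cite{bro17} proved hyperbolicity in large degree, and B\'erczi and Kirwan \cite{bk24} gave a bound of order $n^4$. Guo, Hou and Xie have recently settled the case $n=3$ \cite{ghx2}. For large $n$ they also reach the optimal degree for almost every hypersurface (see \cite{ghx1} and \cite[Section 1]{ghx3}). There is a parallel line of constructions by degeneration. It includes Duval's sextic surfaces \cite{duv04}, Liu's Horikawa surfaces \cite{liu18}, and Huynh's hypersurfaces of degree $d\geq (n+2)^2/4$ in $\bP^n$ \cite{huy16b}.

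These results do not provide negatively curved metrics, whose existence is a strictly stronger property. Indeed, Demailly \cite[Section 8]{dem97} found hyperbolic surfaces with no negatively curved Hermitian, or even Finsler, metric (see also \cite{bg26}). Nor can one obtain metrics on smooth hypersurfaces in $\bP^n$, $n\geq 3$, from symmetric differentials, since there are none \cite{sak79}. The closest published construction is due to Mohsen \cite{moh22}. He obtained K\"ahler metrics of negative holomorphic sectional curvature on complete intersections of sufficiently large degree whose codimension is at least twice their dimension.

Our first result gives negative curvature in codimension one and in quadratic degree. This is the order of growth of Huynh's examples, where the conclusion is hyperbolicity alone.

\begin{thm}\label{main}
There is an absolute constant $C_0$ with the following property. For every $n\geq 2$ and every $d\geq C_0n^2$, there is a non-empty Euclidean open set of smooth hypersurfaces of degree $d$ in $\bP^n$ that are negatively curved.
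\end{thm}

The same bound holds in any projective manifold of dimension $n$ with an ample and globally generated line bundle (see Theorem \ref{general}).

For products of lines we determine the lowest degree up to a constant factor. In this case negative curvature and hyperbolicity first occur in degrees of the same order.

\begin{thm}\label{main2}
There is an absolute constant $C_0$ such that the following holds for all $n\geq 2$ and all positive integers $d_1,\dots,d_n$.
\begin{itemize}
\item If $\min_i d_i\geq C_0n$, then some smooth hypersurface of multidegree $(d_1,\dots,d_n)$ in $(\bP^1)^n$ is negatively curved.
\item If $\min_i d_i\leq n-2$, then every hypersurface of this multidegree contains a rational curve.
\end{itemize}
\end{thm}

The second assertion is elementary. We do not reach linear degree in $\bP^n$, and we do not claim that our metrics are K\"ahler (see Remark \ref{finalrmk}).

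The existence statements are proved in three steps. In step 1, we choose an arrangement $D$ made of members of pencils. Poincar\'e metrics on the bases of these pencils give a negatively curved metric off $D$, with a large margin in the curvature inequality. A small deformation $X$ of $D$ meets $D$, so the poles of this metric have to be removed along $X\cap D$. In step 2, we develop two ways of gluing metrics for this purpose. The first removes poles along a stratum and uses up a fixed part of the margin. The second confines such a modification to the vicinity of a divisor and uses up none of it. In step 3, we build the equation of $X$ one stratum at a time and modify the metrics as we go. There are exponentially many strata, but thanks to the second kind of gluing, the margin is reduced only once for each dimension.
\smallskip

\emph{Historical remark.} Sums of negatively curved metrics were introduced and glued by Grauert and Reckziegel \cite{gr65}; see also Wu \cite{wu73} and Cowen \cite{cow73}. The successive deformation of an equation towards monomials is Duval's refinement \cite{duv04} of the method of Zaidenberg \cite{zai89} and Shiffman--Zaidenberg \cite{sz02}. It was extended to higher dimensions in \cite{huy16a,huy16b} and applied to double covers in \cite{liu18}, which was our starting point. These papers use Brody's lemma at each stage. Our contribution is to replace the limits of entire curves by a construction of metrics.
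\medskip

Section \ref{glue} contains the gluing lemmas. In Section \ref{duval} we carry out the induction on strata for a general arrangement (see Proposition \ref{criterion}). Section \ref{pencils} provides the arrangements in $\bP^n$ and $(\bP^1)^n$, and the theorems are proved in Section \ref{proofs}.

\subsection*{Notation}
All manifolds are complex. A Hermitian form $g$ is regarded as the function $v\mapsto g(v,\bar v)$ on the holomorphic tangent bundle. \emph{Products and inequalities of forms are products and inequalities of these functions.} For a real function $\phi$ we put
\[
\Lev\phi\,(v)=\sum\phi_{j\bar k}v_j\bar v_k,\qquad B(\phi)=|\partial\phi|^2+|\Lev\phi|.
\]
We denote by $Y$ a projective manifold of dimension $n\geq2$, and by $\omega$ a fixed Hermitian metric on it. On a projective space, $\omega=\Lev\log|x|^2$ is the Fubini--Study metric.

\section{Grauert-Reckziegel's method}\label{glue}

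In this section $\Omega$ is a continuous semipositive form on $Y$. The letters $c,C$ denote positive constants which may depend on the given data.

\begin{defn}
For a smooth semipositive form $g$ and a tangent vector $v$, put
\[
N(g)(v)=\inf_f\ \partial_z\partial_{\bar z}\,g(f'(z))\big|_{z=0},
\qquad N_\Omega(g)=N(g)-\Omega g,
\]
where $f$ runs over the germs of holomorphic curves with $f'(0)=v$.
\end{defn}

If $g$ is positive definite, then $\partial_z\partial_{\bar z}g(f')=g(\nabla_zf')-R(f',\bar f',f',\bar f')$ for the Chern connection, and $\nabla_zf'(0)$ is arbitrary. Hence $N(g)(v)=-R(v,\bar v,v,\bar v)$. Thus negative holomorphic sectional curvature means that $N(g)>0$ on non-zero vectors. The following properties are classical (cf. \cite{gr65,wu73}).

\begin{lem}\label{basic}
Let $g,g'$ be smooth semipositive forms.
\begin{enumerate}[label=(\alph*)]
\item $N_\Omega(g+g')\geq N_\Omega(g)+N_\Omega(g')$, and $N_\Omega(g)(v)\geq0$ whenever $g(v)=0$.
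\item $N(u^*g)\geq u^*N(g)$ for any holomorphic map $u$.
\item $N_\Omega(e^\phi g)=e^\phi\big(N_\Omega(g)+g\Lev\phi\big)$ for any smooth real function $\phi$.
\item If $N(g)$ is finite, $\theta\geq 0$ is smooth and $\delta>0$, then
\[
N_\Omega(\theta^4g)\geq\theta^4N_\Omega(g)-4\theta^2gB(\theta),\qquad
4\theta^2gB(\theta)\leq\delta\theta^4g^2+4B(\theta)^2/\delta.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $a(z)=g(f'(z))$. If $g(v)=0$, then $a$ has a minimum at $0$. With this observation, (a) and (b) follow from the definition, and so does (c) when $g(v)=0$. Suppose that $g(v)>0$. Replacing $f(z)$ by $f(z+bz^2/2)$ changes $a_{z\bar z}(0)$ into the value at $0$ of $a_{z\bar z}+2\mathrm{Re}(\bar b a_z)+|b|^2a$. Minimizing in $b$ gives
\[
N(g)(v)=g(v)\inf_f\,(\log a)_{z\bar z}(0),
\]
which implies (c). Where $\theta>0$, the first inequality in (d) follows from (c) and the identity $\theta^4\Lev\log\theta^4=4\theta^3\Lev\theta-4\theta^2|\partial\theta|^2$, provided $\theta\leq1$. Where $\theta=0$ it follows from (a). \emph{All cutoff functions, in (d) and below, are understood to take values in $[0,1]$.} The last inequality is that of the arithmetic and geometric means.
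\end{proof}

\begin{defn}
An \emph{$\Omega$-metric} on an open subset of $Y$ is a smooth Hermitian metric $g$ such that
\[
g\geq c\,\omega\quad\text{and}\quad N_\Omega(g)\geq\kappa g^2
\]
for some constants $c,\kappa>0$. A pair $(K,F)$ of compact subsets of $Y$ is \emph{$\Omega$-negative} if $K$ has an open neighborhood $V$ in $Y$ such that $V\setminus F$ carries an $\Omega$-metric.
\end{defn}

The form $\Omega$ is the margin mentioned in the introduction, and $F$ is the set where poles are allowed. A pair stays $\Omega$-negative when $K$ or $\Omega$ is decreased. By the Cauchy--Schwarz inequality, a finite sum $G=\sum G_\alpha$ of smooth semipositive forms is an $\Omega$-metric as soon as
\begin{equation}\label{sum}
G\geq c\,\omega\quad\text{and}\quad N_\Omega(G)\geq c\sum G_\alpha^2.
\end{equation}
We fix a smooth function $\vartheta:\bR\to[0,1]$ that equals $0$ near $(-\infty,1]$ and $1$ near $[2,\infty)$.

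\begin{lem}[Removal of poles]\label{removal}
Let $\sigma\geq0$ be a smooth function on $Y$ with zero set $A$. Let $\Omega_A$ be a continuous semipositive form on $Y$ with $\Lev\log\sigma\geq-\Omega_A$ off $A$. Assume that $(K,F)$ is $(\Omega+3\Omega_A)$-negative and that $(K\cap A,F')$ is $\Omega$-negative. Then for some $\eta>0$ the pair $(K,F'')$ is $\Omega$-negative, where
\[
F''=F'\cup\big(F\cap\{\sigma\geq\eta\}\big).
\]
\end{lem}

\begin{proof}
Let $g$ on $V\setminus F$ and $g'$ on $V'\setminus F'$ be the given metrics, with a common constant $\kappa$. Choose an open set $V_0$ with $K\subset V_0\Subset V$ and $\overline{V_0}\cap A\subset V'$. Then choose $r>0$ with $\overline{V_0}\cap\{\sigma\leq2r\}\subset V'$. For $0<\eta<r/2$ put
\[
\theta=\vartheta(\sigma/\eta),\qquad\chi=1-\vartheta(\sigma/r),\qquad
G=\theta^4\sigma^3g+\eps\chi^4g'.
\]
This is a smooth metric on $V_0\setminus F''$, bounded below by a positive multiple of $\omega$. By Lemma \ref{basic}(c) we have $N_\Omega(\sigma^3g)\geq\kappa\sigma^3g^2$.

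Where $\sigma\geq r$, Lemma \ref{basic} gives
\[
N_\Omega(G)\geq\kappa r^3g^2+\eps\big(\tfrac\kappa2\chi^4g'^2-C\omega^2\big),
\]
with $C$ independent of $\eps$ and $\eta$. Fix $\eps>0$ so small that $\eps C\omega^2\leq\kappa r^3g^2/2$. Where $\sigma\leq r$, it gives
\[
N_\Omega(G)\geq\tfrac\kappa2\theta^4\sigma^3g^2-\tfrac8\kappa\sigma^3B(\theta)^2+\eps\kappa g'^2.
\]
Since $\sigma$ is smooth and non-negative on a compact manifold, Taylor's formula yields $|\partial\sigma|^2\leq C\sigma\omega$. Hence $B(\theta)\leq C\omega/\eta$. Moreover $B(\theta)=0$ where $\sigma\geq2\eta$, so $\sigma^3B(\theta)^2\leq C\eta\,\omega^2$. For small $\eta$ the negative term is at most $\eps\kappa g'^2/2$ in absolute value. Thus \eqref{sum} holds in both regions.
\end{proof}

For the rest of this section, let $\mu$ be a non-zero holomorphic section of a line bundle on $Y$. Put $Z=\{\mu=0\}$ and $\rho=|\mu|^2$, where the Hermitian norm is scaled so that $\rho\leq1/2$. Note that $|\Lev\log\rho|\leq C\omega$ off $Z$.

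\begin{lem}\label{cusp}
Let $g$ be an $\Omega$-metric on $U$. Let $O$ be compact, and let $O_1$ be an open set whose closure lies in the interior of $O$. Then $U\setminus(Z\cap O)$ carries an $\Omega$-metric $G$ such that
\[
|\partial\log\rho|^2\leq C(\log\rho)^2\,G\quad\text{on }(U\cap O_1)\setminus Z.
\]
\end{lem}

\begin{proof}
Choose finitely many open sets $W_\alpha\subset O$ on which $\mu$ is represented by holomorphic functions $m_\alpha$ with $|m_\alpha|<1/2$, together with cutoff functions $\chi_\alpha$ compactly supported in $W_\alpha$, such that the sets $\{\chi_\alpha=1\}$ cover $O_1$. The form
\[
p_\alpha=\frac{|dm_\alpha|^2}{|m_\alpha|^2(\log|m_\alpha|^2)^2}
\]
is a pull-back of the Poincar\'e metric of the punctured disc, so $N(p_\alpha)\geq2p_\alpha^2$. Hence $N_\Omega(p_\alpha)\geq p_\alpha^2-C\omega^2$, and Lemma \ref{basic}(d) gives
\[
N_\Omega(\chi_\alpha^4p_\alpha)\geq\tfrac12\chi_\alpha^4p_\alpha^2-C\omega^2.
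\]
Therefore $G=g+\eps\sum\chi_\alpha^4p_\alpha$ satisfies \eqref{sum} for small $\eps>0$. The required estimate holds because $\log\rho-\log|m_\alpha|^2$ is smooth on $W_\alpha$.
\end{proof}

The point of the next lemma is that $\Omega$ is the same in the hypothesis and in the conclusion, while new poles along $Z$ appear only close to old poles.

\begin{lem}[Patching along a divisor]\label{patch}
Assume that $(K,F)$ and $(K',F')$ are $\Omega$-negative and that $K\cap Z\subset K'\subset Z$. Let $O$ be a compact neighborhood of $(F\cup F')\cap Z$ in $Y$. Then for some $\eta>0$ the pair $(K\cup K',F'')$ is $\Omega$-negative, where
\[
F''=\big(F\cap\{\rho\geq\eta\}\big)\cup\big((F'\cup Z)\cap O\big).
\]
\end{lem}

\begin{proof}
Let $g$ on $V\setminus F$ and $g'$ on $V'\setminus F'$ be the given metrics. Choose an open set $O_1\supset(F\cup F')\cap Z$ whose closure lies in the interior of $O$. After deleting $Z\cap O$ from the domain of $g'$, we may assume by Lemma \ref{cusp} that
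\begin{equation}\label{cuspest}
|\partial\log\rho|^2\leq C(\log\rho)^2g'\quad\text{at the points of $O_1$ in this domain.}
\end{equation}
Let $\kappa$ be a common constant for $g$ and $g'$. As before, choose an open set $V_0$ with $K\subset V_0\Subset V$ and a number $0<r<1$ such that
\[
\overline{V_0}\cap\{\rho\leq2r\}\subset V',\qquad(F\cup F')\cap\{\rho\leq2r\}\subset O_1.
\]
The set $(\overline{V_0}\cap\{\rho\leq2r\})\setminus O_1$ is a compact subset of $V\setminus F$, so $g\leq C\omega$ on it. Therefore
\begin{equation}\label{compare}
g\leq Cg'\quad\text{on }(V_0\cap\{0<\rho\leq2r\})\setminus O_1.
\end{equation}

For $\beta>0$ and $0<\eta<r/2$ put $\ell=\log(\rho+\eta)$ and $\psi=(\rho+\eta)^{\beta/2}$, so that $0<\psi\leq1$. Since $\ell$ is a convex function of $\log\rho$ with slope in $(0,1)$, we have $\Lev\ell\geq-C\omega$ uniformly in $\eta$. Hence
\[
\Lev\psi\geq\tfrac{\beta^2}4\psi|\partial\ell|^2-C\beta\omega.
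\]
Both $g$ and $g'$ dominate positive multiples of $\omega$. By Lemma \ref{basic}(c), we can therefore fix a small $\beta$, independent of $\eta$, such that
\begin{equation}\label{twist}
N_\Omega(\rho^\beta g)\geq\tfrac\kappa2\rho^\beta g^2\ \text{ off }Z,\qquad
N_\Omega(e^\psi g')\geq\tfrac\kappa2g'^2+\tfrac{\beta^2}4\psi|\partial\ell|^2g'.
\end{equation}
Define
\[
\theta=\vartheta(\rho/\eta),\qquad\chi=1-\vartheta(\rho/r),\qquad
G=\theta^4\rho^\beta g+\eps\chi^4e^\psi g'.
\]
The open set $V''=V_0\cup(V'\cap\{\rho<\eta\})$ contains $K\cup K'$. By the choice of $r$, the form $G$ is smooth on $V''\setminus F''$ and dominates a positive multiple of $\omega$. We verify the second condition in \eqref{sum}. The constants $c,C$ below do not depend on $\eps$ or $\eta$.

Where $\rho\geq r$, we have
\[
N_\Omega(G)\geq\tfrac\kappa2r^\beta g^2+\eps\big(\tfrac\kappa4\chi^4g'^2-C\omega^2\big).
\]
Fix $\eps>0$ so small that $\eps C\omega^2\leq\kappa r^\beta g^2/4$. Where $\rho\leq\eta$ or $2\eta\leq\rho\leq r$, both cutoffs are locally constant and \eqref{twist} suffices.

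It remains to treat the shell $\eta\leq\rho\leq2\eta$. There $\psi\geq\eta^{\beta/2}$ and $|\partial\ell|\geq|\partial\log\rho|/2$. Also, $\theta$ is a function of $\log\rho$ whose first two derivatives are bounded uniformly in $\eta$. Hence $B(\theta)\leq C(|\partial\log\rho|^2+\omega)$, and
\begin{equation}\label{shell}
N_\Omega(G)\geq\tfrac\kappa2\theta^4\rho^\beta g^2+\tfrac{\eps\kappa}2g'^2+c\,\eps\eta^{\beta/2}|\partial\log\rho|^2g'-E,
\end{equation}
where $E=4\theta^2\rho^\beta gB(\theta)$. We distinguish two cases.
\smallskip

\textbf{Case 1.} The point is not in $O_1$. Then \eqref{compare} gives
\[
E\leq C\eta^\beta\big(|\partial\log\rho|^2g'+g'^2\big).
\]

\textbf{Case 2.} The point is in $O_1$. Then $B(\theta)\leq C(\log\eta)^2g'$ by \eqref{cuspest}, and Lemma \ref{basic}(d) gives
\[
E\leq\tfrac\kappa4\theta^4\rho^\beta g^2+C\eta^\beta(\log\eta)^4g'^2.
\]

In both cases, once $\eta$ is small enough, $E$ is at most half the sum of the three other terms on the right of \eqref{shell}. This proves \eqref{sum}.
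\end{proof}

\section{Zaidenberg-Duval's method}\label{duval}

Let $\{H_j\}$ be a non-empty finite set of prime divisors on $Y$ all of whose non-empty intersections are irreducible. We call these intersections \emph{flats}, and we count $Y$ itself as a flat. For a flat $L$ put
\[
D_L=\bigcup_{H_j\not\supset L}H_j.
\]
Let $L^{(m)}$ be the union of the flats of dimension at most $m$ contained in $L$. In particular $L^{(-1)}=\emptyset$ and $Y^{(n-1)}=D_Y$.

We fix a line bundle $\sH$, a continuous semipositive form $\Omega_0$, and the following data:
\begin{enumerate}[label=(\roman*)]
\item for each flat $A$, a section $\mu_A\in H^0(Y,\sH)$ with zero set $D_A$;
\item for each flat $A\neq Y$, a smooth function $\sigma_A\geq0$ with zero set $A$, and a continuous semipositive form $\Omega_A$ on $Y$ with $\Lev\log\sigma_A\geq-\Omega_A$ off $A$.
\end{enumerate}
Condition (i) is the analogue of condition (c) in \cite[Lemma 2.2]{liu18}.

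\begin{defn}
For $0\leq m\leq n-1$, a \emph{margin of level $m$} is a form
\[
\Omega=\Omega_0+3(\Omega_{A_1}+\dots+\Omega_{A_k}),\qquad0\leq k\leq n-1-m,
\]
where the $A_i$ are flats other than $Y$, not necessarily distinct. A compact set $P\subset Y$ is \emph{admissible} if for every flat $L$, every $m$ and every margin $\Omega$ of level $m$, there is a compact set $F\subset D_L\setminus P$ such that $(L^{(m)},F)$ is $\Omega$-negative.
\end{defn}

For a set $\cT$ of flats and a section $s\in H^0(Y,\sH)$, write
\[
P(\cT,s)=\{s=0\}\cap\bigcup_{J\in\cT}J.
\]

\begin{lem}\label{step}
Let $\cT$ be a set of flats that contains every subflat of each of its members. Let $A\neq Y$ be a flat not in $\cT$ all of whose proper subflats are in $\cT$. If $P(\cT,s)$ is admissible, then so is $P(\cT\cup\{A\},\mu_A+ts)$ for $0<|t|\ll1$.
\end{lem}

\begin{proof}
Denote the two sets by $P$ and $P_t$. Put $Z=D_A$ and $\rho=|\mu_A|^2$, scaled as in Section \ref{glue}. A flat not containing $A$ lies in some $H_j\not\supset A$, hence in $Z$. This applies to every member of $\cT$. A flat containing $A$ meets $Z$ in a union of proper subflats. In particular, $A\cap Z$ is a union of members of $\cT$. Since $\mu_A$ vanishes on $Z$ and $t\neq0$, we obtain
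\begin{equation}\label{Pt}
P_t\cap Z=P,\qquad P_t\setminus Z\subset A\cap\{0<\rho\leq C|t|^2\}.
\end{equation}

There are finitely many triples $(L,m,\Omega)$, so we may fix one of them. Choose a compact set $F\subset D_L\setminus P$ such that $(L^{(m)},F)$ is $\Omega$-negative.
\smallskip

\textbf{Case 1.} $L\not\supset A$.

Then $L\subset Z$. By \eqref{Pt}, the compact set $F\cap P_t$ is disjoint from $Z$, so $\rho>r$ on it for some $r>0$. We replace $F$ by $F\cap\{\rho\leq r\}$ and intersect the neighborhood of $L^{(m)}$ with $\{\rho<r\}$. The same metric then has the required property.
\smallskip

\textbf{Case 2.} $L\supset A$.

Then $Z\subset D_L$. Let $K$ be the union of the flats $J$ with $A\subset J\subset L$ and $\dim J\leq m$. By the first paragraph,
\[
L^{(m)}=K\cup(L^{(m)}\cap Z),\qquad K\cap Z\subset L^{(m-1)},\qquad K\cap Z\cap A\subset A^{(m-1)}.
\]

We first remove the poles along $A\setminus Z$ near $K\cap Z$. If $m\geq1$, then $\Omega+3\Omega_A$ and $\Omega$ are both margins of level $m-1$. Since $P$ is admissible, there are compact sets $F'\subset D_L\setminus P$ and $F''\subset Z\setminus P$ such that $(K\cap Z,F')$ is $(\Omega+3\Omega_A)$-negative and $(K\cap Z\cap A,F'')$ is $\Omega$-negative. Lemma \ref{removal} gives an $\Omega$-negative pair $(K\cap Z,F_1)$ with
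\[
F_1\subset D_L\setminus P,\qquad F_1\cap A\subset Z.
\]
If $m=0$, then $K\cap Z$ is empty and we take $F_1=\emptyset$.

Next we apply Lemma \ref{patch} to $(K,F)$ and $(K\cap Z,F_1)$, choosing $O$ disjoint from $P$. We get a number $\eta>0$ and an $\Omega$-negative pair $(K,F_2)$ with
\[
F_2\subset D_L\setminus P,\qquad F_2\cap A\subset Z\cup\{\rho\geq\eta\}.
\]
So far nothing depends on $t$. By \eqref{Pt}, the set $F_2$ is disjoint from $P_t$ whenever $0<C|t|^2<\eta$. Fix such a $t$.

Finally we apply Lemma \ref{patch} to $(K,F_2)$ and $(L^{(m)}\cap Z,F)$. By \eqref{Pt}, the compact set $(F_2\cup F)\cap Z$ is disjoint from $P_t$, so this time $O$ can be chosen disjoint from $P_t$. We obtain an $\Omega$-negative pair $(L^{(m)},F_3)$ with
\[
F_3\subset F_2\cup(D_L\cap O)\subset D_L\setminus P_t.\qedhere
\]
\end{proof}

\begin{prop}\label{criterion}
Assume that $(L,D_L)$ is $\Omega$-negative for every flat $L$ and every margin $\Omega$ of level $0$. Then some divisor in $|\sH|$ has an open neighborhood in $Y$ that carries an $\Omega_0$-metric.
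\end{prop}

\begin{proof}
Every margin is also a margin of level $0$, so the hypothesis implies that the empty set is admissible. Start with $\cT=\emptyset$ and any section. Apply Lemma \ref{step} to the flats other than $Y$ in order of increasing dimension. We end with a section $s$ for which $\{s=0\}\cap D_Y$ is admissible.

Taking $L=Y$ and $m=n-1$, we find an open set $V\supset D_Y$, a compact set $F\subset D_Y\setminus\{s=0\}$, and an $\Omega_0$-metric on $V\setminus F$. For $0<|t|\ll1$, the divisor $\{\mu_Y+ts=0\}$ lies in $V$ and meets $D_Y$ only where $s=0$. Hence it lies in $V\setminus F$.
\end{proof}

\section{Arrangements of pencils}\label{pencils}

All numbered constants in this section are absolute.

\begin{lem}\label{line}
There is $c_1>0$ such that for every integer $q\geq3$ there are two disjoint sets $E,E'\subset\bP^1$ of $q$ points each with the following property. The complement of each of them carries a metric $h$ with $N(h)=h^2$ and $h\geq c_1q\,\omega$.
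\end{lem}

\begin{proof}
It is enough to find $E$, since $E'$ can be a general rotation of it. For a finite set $E$ with at least three points, let $h_E$ be the complete metric on its complement with $N(h_E)=h_E^2$. It increases with $E$ by the Schwarz lemma. We have $h_{\{0,1,\infty\}}\geq c\,\omega$ for an absolute $c>0$, which settles the case $q<50$.

Otherwise put $k=\lfloor\sqrt{q/50}\rfloor$. Let $E$ consist of the points $(a+ib)/k$ with integers $|a|,|b|\leq2k$, together with their inverses. Then $\infty\in E$ and $\#E\leq50k^2\leq q$. For $|z_0|\leq1$ there is $w$ with $|z_0-w|\leq1/k$ and $w,w+1/k\in E$. The Schwarz lemma for $z\mapsto k(z-w)$ gives $h_E\geq ck^2\omega/4$ at $z_0$, if $z_0\notin E$. The same holds for $|z_0|\geq1$ by symmetry. Finally we add points to $E$ until it has $q$ elements.
\end{proof}

The next lemma is an instance of the standard net argument for random matrices.

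\begin{lem}\label{random}
There are $c_2>0$ and a positive integer $C_2$ with the following property. For every $n\geq 2$ there are $M=C_2(n+1)$ linear projections $u_i:\bP^n\dashrightarrow\bP^1$ such that, for every $x\in\bP^n$ and $v\in T_x\bP^n$, at least $M/2$ of the $u_i$ are defined at $x$ and satisfy $u_i^*\omega(v)\geq c_2\,\omega(v)$.
\end{lem}

\begin{proof}
Let $u_i$ be given by independent $2\times(n+1)$ matrices $T_i$ with standard complex Gaussian entries. Almost surely they all have rank two. Every unit tangent vector is the velocity at $0$ of $z\mapsto[J(e_1+ze_2)]$ for some linear isometry $J:\bC^2\to\bC^{n+1}$, and
\[
u_i^*\omega(v)=|\det T_iJ|^2/|T_iJe_1|^4.
\]
For fixed $J$, the $T_iJ$ are independent standard Gaussian $2\times2$ matrices. Choose an absolute $a\geq1$ such that both singular values of such a matrix lie in $[1/a,a]$ with probability at least $7/8$. By Hoeffding's inequality, the probability that this fails for more than $M/4$ indices is at most $e^{-M/32}$.

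The expected operator norm of a standard Gaussian $k\times l$ matrix is at most an absolute multiple of $\sqrt k+\sqrt l$ \cite[Section 4.4]{ver18}. Apply this to the $2M\times(n+1)$ matrix formed by the $T_i$. For an absolute $b$, with probability at least $1/2$ we have
\begin{equation}\label{opnorm}
\sum_i\|T_iQ\|^2\leq bM\|Q\|^2\quad\text{for all linear }Q:\bC^2\to\bC^{n+1},
\end{equation}
in the Hilbert--Schmidt norm.

Choose $\delta>0$ with $16a^2b\delta^2\leq1$. The isometries $J$ lie on a sphere of radius $\sqrt2$ in $\bR^{4(n+1)}$, so they admit a $\delta$-net with at most $(1+3/\delta)^{4(n+1)}$ elements. If $C_2$ is large enough, there is therefore a choice of the $T_i$ that satisfies \eqref{opnorm} and has the following property: for each $J_0$ in the net, at least $3M/4$ of the $T_iJ_0$ have their singular values in $[1/a,a]$.

Given $J$, take $J_0$ in the net with $\|J-J_0\|\leq\delta$. By \eqref{opnorm}, we have $\|T_i(J-J_0)\|>1/(2a)$ for at most $M/4$ indices. Hence at least $M/2$ of the $T_iJ$ have their singular values in $[1/(2a),2a]$. The lemma follows with $c_2=(2a)^{-8}$.
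\end{proof}

\begin{cor}\label{arr_pn}
Put $c_3=c_1c_2/8$. For every $q\geq3$ there is an arrangement of at most $2qM$ hyperplanes in $\bP^n$ such that, for every flat $L$, the set $D_L$ is non-empty and the pair $(L,D_L)$ is $c_3q\,\omega$-negative.
\end{cor}

\begin{proof}
Take the members over $E\cup E'$ of the pencils $u_1,\dots,u_M$. Fix a flat $L$, and let $I$ be the set of indices $i$ such that $L$ is not contained in the center of $u_i$. For $i\in I$, at most one member of the $i$-th pencil contains $L$. So for one of the sets $E,E'$, all the members over it lie in $D_L$. Let $h_i$ be the pull-back by $u_i$ of the corresponding metric from Lemma \ref{line}. The form $g=\sum_{i\in I}h_i$ is smooth off $D_L$, and
\[
N(g)\geq\sum_{i\in I}h_i^2\geq g^2/M.
\]

For a unit vector of $T\bP^n$ at a point of $L$, the $M/2$ indices given by Lemma \ref{random} belong to $I$. In particular $I$ and $D_L$ are non-empty. By continuity and compactness, $L$ has a neighborhood $V$ over which each unit vector $v$ satisfies $u_i^*\omega(v)\geq c_2/2$ for at least $M/2$ indices in $I$. Hence $g\geq c_1c_2qM\omega/4$ on $V\setminus D_L$. On this set we conclude that
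\[
N(g)\geq c_3q\,\omega g+g^2/(2M).\qedhere
\]
\end{proof}

On $(\bP^1)^n$ we adapt the metric to the margin.

\begin{cor}\label{arr_prod}
Let $Y=(\bP^1)^n$, and let $q\geq3$ satisfy $c_1q\geq132n$. Consider the divisors $\{z_i=a\}$ with $1\leq i\leq n$ and $a\in E\cup E'$. Put $\Omega_0=0$. Then the data $\sigma_A,\Omega_A$ can be chosen so that $(L,D_L)$ is $\Omega$-negative for every flat $L$ and every margin $\Omega$ of level $0$.
\end{cor}

\begin{proof}
Let $\omega_i$ be the Fubini--Study metric of the $i$-th factor, and put $\omega=\sum\omega_i$. Consider a flat $A=\{z_i=a_i\text{ for }i\in I\}$ with $I\neq\emptyset$. For $i\in I$ put $t_i=|w_i|^2/(1+|w_i|^2)$, where $w_i$ is the image of $z_i$ under a rotation taking $a_i$ to $0$. Then
\[
\Lev t_i=(1-2t_i)\omega_i,\qquad\Lev\log t_i=-\omega_i\quad\text{where }t_i>0.
\]
Define
\[
\sigma_A=\sum_{i\in I}t_ie^{t_i},\qquad\tau=\sum_{i\in I}t_i,\qquad
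\lambda_{A,i}=\frac{t_i}{1+\tau},\qquad\Omega_A=11\sum_{i\in I}\lambda_{A,i}\,\omega_i,
\]
and put $\lambda_{A,i}=0$ for $i\notin I$. We have $\Lev\log(t_ie^{t_i})=-2t_i\omega_i$. We also have $t_i/\tau\leq2/(1+\tau)$, because $t_i\leq\min(1,\tau)$. The convexity of $\log\sum e^{x_i}$ now gives
\[
\Lev\log\sigma_A\geq-2\sum_{i\in I}\frac{t_i^2e^{t_i}}{\sigma_A}\,\omega_i
\geq-2e\sum_{i\in I}\frac{t_i^2}\tau\,\omega_i\geq-\Omega_A.
\]
This holds where all $t_i>0$, and hence on $Y\setminus A$ by continuity. Moreover, $\Lev\log(1+\tau)\leq\omega$. Thus
\begin{equation}\label{weights}
\sum_i\lambda_{A,i}\leq1,\qquad\Lev\log\lambda_{A,i}\geq-2\omega\quad\text{where }\lambda_{A,i}>0.
\end{equation}

Now fix a flat $L$ and a margin $\Omega=3(\Omega_{A_1}+\dots+\Omega_{A_k})$ with $k\leq n-1$. For each $i$, choose one of the sets $E,E'$ over which no fiber of $z_i$ contains $L$. Let $h_i$ be the pull-back by $z_i$ of the corresponding metric. On $Y\setminus D_L$ put
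\[
g=\sum_i\lambda_ih_i,\qquad\lambda_i=1+\sum_{j=1}^k\lambda_{A_j,i}.
\]
Then $\sum\lambda_i\leq2n$. By Lemma \ref{basic}, \eqref{weights} and the Cauchy--Schwarz inequality,
\[
N(g)\geq\sum_i\lambda_ih_i^2-2\omega g\geq\frac{g^2}{2n}-2\omega g.
\]
On the other hand, $g\geq c_1q(\omega+\Omega/33)\geq4n(33\omega+\Omega)$. Hence $N_\Omega(g)\geq g^2/(4n)$.
\end{proof}

\section{Proofs}\label{proofs}

\begin{emp}[\textit{Proof of Theorem \ref{main}}]
Put $q=\lfloor d/(2M)\rfloor$, where $M=C_2(n+1)$. If $C_0$ is large enough and $d\geq C_0n^2$, then $q\geq3$ and $c_3q\geq6n$. Take the arrangement of Corollary \ref{arr_pn}, with $\sH=\mathcal O(d)$ and $\Omega_0=(c_3q/2)\,\omega$.

For each flat $A$, the set $D_A$ is a non-empty union of at most $d$ hyperplanes. Hence it is the zero set of a product $\mu_A$ of $d$ linear forms. If $A\neq\bP^n$ is cut out by linear forms $l_1,\dots,l_k$, put $\sigma_A=\sum|l_j(x)|^2/|x|^2$. Then $\Lev\log\sigma_A\geq-\omega$, so we may take $\Omega_A=\omega$. Every margin is at most
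\[
\big(c_3q/2+3(n-1)\big)\omega\leq c_3q\,\omega.
\]
By Corollary \ref{arr_pn} and Proposition \ref{criterion}, some hypersurface of degree $d$ has a neighborhood $U$ with an $\Omega_0$-metric. The smooth hypersurfaces of degree $d$ contained in $U$ form a non-empty Euclidean open set. By Lemma \ref{basic}(b), the induced metric on each of them has negative holomorphic sectional curvature.
\qed
\end{emp}

We can now pass to an arbitrary ambient manifold without changing the degree bound.

\begin{thm}\label{general}
Let $Y$ be a projective manifold of dimension $n\geq2$, and let $\sH$ be an ample and globally generated line bundle on $Y$. For every $d\geq C_0n^2$, some smooth member of $|\sH^{\otimes d}|$ is negatively curved.
\end{thm}

\begin{proof}
A general choice of $n+1$ sections of $\sH$ gives a finite morphism $\pi:Y\to\bP^n$. By Theorem \ref{main} and Bertini's theorem, there is a smooth hypersurface $X$ of degree $d$ with a metric $g$ satisfying $N(g)\geq\kappa g^2$, such that $X'=\pi^{-1}(X)$ is smooth.

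Cover $X$ by finitely many open sets $U_\alpha$ such that each $\pi^{-1}(U_\alpha)$ lies in a disjoint union of coordinate balls of $X'$. Suitably scaled Bergman metrics of the balls give metrics $h_\alpha$ on $\pi^{-1}(U_\alpha)$ with $N(h_\alpha)\geq h_\alpha^2$. Let $\chi_\alpha$ be the pull-backs of a partition of unity subordinate to this cover. Then $B(\chi_\alpha)\leq C\pi^*g$. Lemma \ref{basic} gives
\[
N\Big(\pi^*g+\eps\sum\chi_\alpha^4h_\alpha\Big)\geq(\kappa-C\eps)(\pi^*g)^2+\frac\eps2\sum\chi_\alpha^4h_\alpha^2.
\]
For small $\eps>0$ this is positive on non-zero vectors.
\end{proof}

\begin{emp}[\textit{Proof of Theorem \ref{main2}}]
Suppose first that $d_1\leq n-2$. Regard the equation as a binary form of degree $d_1$ in the first factor. Its $d_1+1\leq n-1$ coefficients are sections of an ample line bundle on $(\bP^1)^{n-1}$, so they have a common zero $y$. The hypersurface then contains $\bP^1\times\{y\}$.

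For the existence part, put $q=\max(3,\lceil132n/c_1\rceil)$ and take $C_0$ so large that $C_0n\geq2q$ for all $n$. Use the arrangement of Corollary \ref{arr_prod}, with $\sH=\mathcal O(d_1,\dots,d_n)$. For each flat $A$ and each $i$, the set $D_A$ has either $2q$ or $2q-1$ components that are fibers of $z_i$. Since $d_i\geq2q$, it is the zero set of a section of $\sH$. By Proposition \ref{criterion}, some divisor in $|\sH|$ has a neighborhood with a $0$-metric. A general nearby divisor is smooth by Bertini's theorem, and it is negatively curved by Lemma \ref{basic}(b).
\qed
\end{emp}

\begin{rem}\label{finalrmk}
\begin{enumerate}[label=(\alph*)]
\item The metrics in Theorem \ref{main} satisfy $N(g)\geq c_0(d/n)\,\omega g$ for an absolute $c_0>0$. Let $f:\Gamma\to X$ be a non-constant map from a smooth projective curve of genus $\gamma$ to one of these hypersurfaces. The Gauss--Bonnet formula for $f^*g$ gives
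\[
2\gamma-2\geq c_0\,\frac dn\,\deg f^*\mathcal O(1)+\sum_{p\in\Gamma}\operatorname{ord}_p(df).
\]
The last term is the one responsible for Demailly's examples \cite[Section 8]{dem97}.
\item The exponent $2$ in Theorem \ref{main} arises as follows. An arrangement of $d$ hyperplanes provides a margin of order $d/n$, and the induction uses a margin of order $n$. We do not know whether negatively curved hypersurfaces exist in $\bP^n$ in degree $O(n)$, let alone in the range of Conjecture \ref{kob}.
\item Multiplication by cutoff functions does not preserve the K\"ahler condition, so the argument gives only Hermitian metrics. The constant $C_0$ has not been optimized. In particular, we do not decide whether a quintic surface, or one of the Horikawa surfaces of \cite{liu18}, can be negatively curved.
\end{enumerate}
\end{rem}

\end{document}
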